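\documentclass[12pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[left=30mm, right=30mm, top=20mm, bottom=20mm]{geometry}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\setlist[enumerate]{label=(\alph*)}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ot}{\mathbin{\bar{\otimes}}}
\DeclareMathOperator{\Tr}{Tr}
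\DeclareMathOperator{\id}{id}

\begin{document}

\title{Hyperbolic Groups Which Are Superrigid for von Neumann Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kida showed that mapping class groups are virtually determined by their measure equivalence class, and Ioana, Popa and Vaes found groups which are determined by their von Neumann algebra. We construct hyperbolic groups with both properties. More precisely, every torsion-free hyperbolic group embeds in a hyperbolic group $\Gamma$ such that any group von Neumann equivalent to $\Gamma$ is virtually isomorphic to $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction}

Measure equivalence and isomorphism of group von Neumann algebras are very coarse equivalence relations on countable groups. All infinite amenable groups are measure equivalent \cite{OW80}, and all infinite amenable groups with infinite non-trivial conjugacy classes have the same von Neumann algebra \cite{Co76}. At the other extreme, a group $\Gamma$ is called \emph{ME-superrigid} if every group measure equivalent to $\Gamma$ is virtually isomorphic to it, and \emph{W$^*$-superrigid} if $L\Lambda \cong L\Gamma$ forces $\Lambda \cong \Gamma$.

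After Furman's work on higher rank lattices \cite{Fu99a}, ME-superrigidity was proved by Kida for mapping class groups and for certain amalgams \cite{Ki10, Ki11}, by Guirardel and Horbez for $\mathrm{Out}(F_N)$ \cite{GH21}, and by Horbez and Huang for generalized Higman groups \cite{HH22}. The first W$^*$-superrigid groups were the generalized wreath products of Ioana, Popa and Vaes \cite{IPV13}. Later examples include amalgams \cite{CI18}, graph products \cite{CDD25} and wreath-like products with property (T) \cite{CIOS23}. None of these groups is hyperbolic. For hyperbolic groups the closest results known to us are the rigidity of lattices in $\mathrm{SO}(n,1)$ under an integrability assumption \cite{BFS13}, the uniqueness of Cartan subalgebras \cite{PV14} and, in large-scale geometry, the topologically rigid groups of Kapovich and Kleiner \cite{KK00}.

\subsection*{Superrigidity problem for hyperbolic groups}

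The problem we consider is whether an infinite hyperbolic group can be ME-superrigid, and whether it can be W$^*$-superrigid. To our knowledge both questions were open. We treat them together by means of a notion due to Ishan, Peterson and Ruth \cite{IPR24}.

A \emph{fundamental domain} for an action of a group $L$ on a von Neumann algebra $\M$ is a projection $q \in \M$ with $\sum_{l \in L} l(q) = 1$. A \emph{von Neumann coupling} between $\Gamma$ and $\Lambda$ is a von Neumann algebra $\M$ with a faithful normal semifinite trace and commuting trace-preserving actions of $\Gamma$ and $\Lambda$, each of which has a fundamental domain of finite trace. The groups are \emph{von Neumann equivalent} if such a coupling exists. Measure equivalence is the case where $\M$ is abelian, and an isomorphism $L\Lambda \cong L\Gamma$ gives a coupling with $\M = B(\ell^2\Gamma)$.

Most known proofs of superrigidity recognize subgroups through commutation or normalization. This tool is missing in a hyperbolic group, whose von Neumann algebra is solid \cite{Oz04}. Bischof met a comparable obstacle in the isomorphism problem for groups of Kac-Moody type over $\mathbb{F}_2$, where the torus is trivial \cite{Bi25}. He locates the images of the maximal finite subgroups in residues of rank $2$. As the diagram is complete, any three of these residues around a triangle of the diagram form a \emph{triangle} in the building, and he proves that a triangle has exactly one common chamber. We follow this strategy, with maximal Kazhdan subgroups in place of maximal finite subgroups.

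\begin{thmintro}\label{Main theorem}
Let $R$ be an infinite torsion-free hyperbolic group with property (T). Then $R$ is a quasiconvex subgroup of a torsion-free hyperbolic group $\Gamma$ with the following property. For every countable group $\Lambda$ and every von Neumann coupling $\M$ between $\Gamma$ and $\Lambda$ there exist a homomorphism $\rho: \Lambda \to \Gamma$ with finite kernel and image of finite index, and a fundamental domain for $\Gamma$ which is fixed by $(\rho(\lambda), \lambda)$ for all $\lambda \in \Lambda$.
\end{thmintro}

\begin{corintro}\label{Main corollary}
Every torsion-free hyperbolic group is a quasiconvex subgroup of a non-elementary torsion-free hyperbolic group $\Gamma$ such that the following hold for every countable group $\Lambda$:
\begin{enumerate}
\item If $\Lambda$ is measure equivalent to $\Gamma$, then the quotient of $\Lambda$ by a finite normal subgroup is isomorphic to a subgroup of finite index in $\Gamma$.
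\item If $\theta: L\Lambda \to L\Gamma$ is an isomorphism, then there exist an isomorphism $\rho: \Lambda \to \Gamma$, a character $\chi$ of $\Lambda$ and a unitary $\xi \in L\Gamma$ with $\xi\theta(v_\lambda)\xi^* = \chi(\lambda) u_{\rho(\lambda)}$. Here $u_\gamma$ and $v_\lambda$ are the canonical unitaries.
\item The factor $L\Gamma$ has trivial fundamental group.
\item If $\Gamma \curvearrowright X$ and $\Lambda \curvearrowright Y$ are free ergodic probability measure preserving actions with $L^\infty(X) \rtimes \Gamma \cong L^\infty(Y) \rtimes \Lambda$, then they are virtually conjugate.
\end{enumerate}
\end{corintro}

We are not aware of an earlier example of an infinite group, hyperbolic or not, which is superrigid for von Neumann equivalence. Our groups act on trees, so the results say nothing about the superrigidity of hyperbolic groups which have property (T) themselves.

The group $\Gamma$ is an amalgam of copies $R_1, \ldots, R_n$ of $R$ over a complete graph: any two copies are glued along a cyclic subgroup. We call the elements of $\Gamma$ \emph{chambers} and the cosets $\gamma R_i$ \emph{blocks}. The blocks play the role of the residues of rank $2$, and the maximal cyclic subgroups along which they are glued play the role of walls. A \emph{triangle} consists of three blocks which pairwise lie on three different walls. The proof of Theorem \ref{Main theorem} rests on the following analogue of Bischof's theorem (cf.\ Theorem \ref{Theorem: triangle}). It is much easier than his, because our blocks are assembled along a tree.

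\begin{thmintro}\label{Main theorem: triangle}
The three blocks of a triangle have exactly one chamber in common.
\end{thmintro}

A coupling of $\Gamma$ with itself gives a matrix of projections which behaves like a permutation of the blocks, except that its entries need not commute. We show that the entries coming from the blocks through one chamber do commute, and Theorem \ref{Main theorem: triangle} turns them into a permutation of the chambers. The walls are chosen so that this permutation preserves the labeled Cayley graph of $\Gamma$.

Several other ideas are borrowed. The reduction to self-couplings is due to Furman \cite{Fu99a} and to Monod and Shalom \cite{MS06}. Studying self-couplings through intersection patterns of subgroups is Kida's method \cite{Ki10}, and cycles of Kazhdan subgroups are used in \cite{CDD25}. Proposition \ref{Proposition: tree} is a version for couplings of theorems of Adams and Spatzier \cite{AS90} and of Ioana, Peterson and Popa \cite{IPP08}.

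\subsection*{Overview}

Section \ref{Section: Preliminaries} collects facts about hyperbolic groups and fundamental domains. In Section \ref{Section: The group} we construct $\Gamma$ and describe its walls, and in Section \ref{Section: Triangles} we prove Theorem \ref{Main theorem: triangle}. Section \ref{Section: Kazhdan} contains the fixed point theorem which locates Kazhdan subgroups in a coupling. In Section \ref{Section: Self-couplings} we determine the couplings of $\Gamma$ with itself. Theorem \ref{Main theorem} and Corollary \ref{Main corollary} are deduced in Section \ref{Section: Main result}.

\section{Preliminaries}\label{Section: Preliminaries}

\subsection*{Hyperbolic groups}

Two non-trivial elements of a torsion-free group are \emph{commensurable} if they have conjugate non-trivial powers.

\begin{lemma}\label{Lemma: hyperbolic}
Let $G$ be a torsion-free hyperbolic group. Then the following hold:
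\begin{enumerate}
\item Every non-trivial element lies in a unique maximal cyclic subgroup, and maximal cyclic subgroups are malnormal.
\item Every non-cyclic subgroup contains infinitely many pairwise non-commensurable elements which are not proper powers in $G$.
\item If $g_1, \ldots, g_s$ generate distinct maximal cyclic subgroups and $N$ is large, then $g_1^N, \ldots, g_s^N$ freely generate a quasiconvex subgroup.
\item $G$ is a quasiconvex subgroup of an infinite torsion-free hyperbolic group with property (T).
\end{enumerate}
\end{lemma}
\begin{proof}
Parts $(a)$ and $(c)$ are standard (cf.\ \cite{Gr87}), and $(b)$ is contained in \cite[Section 3]{Ol93}. For $(d)$ let $K$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. The group $G * K$ is hyperbolic relative to $G$, and $K$ is a suitable subgroup in the sense of \cite{Os10}. By \cite[Theorem 2.4]{Os10} it has an infinite torsion-free quotient in which $G$ embeds, which is hyperbolic relative to $G$, and onto which $K$ maps. This quotient is hyperbolic and has property (T), and its peripheral subgroup $G$ is quasiconvex.
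\end{proof}

\begin{theorem}\label{Theorem: combination}
Let $G$ be the fundamental group of a finite graph of hyperbolic groups whose edge groups are quasiconvex in the adjacent vertex groups. Suppose that the segments of the Bass--Serre tree with non-trivial pointwise stabilizer have bounded length. Then $G$ is hyperbolic and the vertex groups are quasiconvex in $G$.
\end{theorem}
\begin{proof}
This is the acylindrical case of the combination theorem \cite{BF92}; see \cite{Ka01}.
\end{proof}

\subsection*{Fundamental domains}

\begin{convention}
Groups are countable. We let $\M$ be a von Neumann algebra with a faithful normal semifinite trace $\Tr$, and we write $\Vert x \Vert_2^2 = \Tr(x^*x)$. All actions on $\M$ preserve the trace, and $\M^L$ denotes the algebra of $L$-fixed elements. Infinite sums in $\M$ converge in the weak$^*$ topology.
\end{convention}

If $q$ is a fundamental domain for $L$ and $L_0 \leq L$, then the sum of the $l(q)$ over representatives $l$ of the cosets $L_0 l$ is a fundamental domain for $L_0$. The first part of the next lemma is taken from \cite{IPR24}.

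\begin{lemma}\label{Lemma: trace}
Let $q$ be a fundamental domain for $L$. Then the following hold:
\begin{enumerate}
\item $\Tr_L(x) := \Tr(qxq)$ defines a faithful normal trace on $\M^L$ which does not depend on $q$. It is invariant under every trace-preserving automorphism of $\M$ commuting with $L$. All fundamental domains have trace $\Tr_L(1)$.
\item If $L$ is infinite, then $0$ is the only positive element of $\M^L$ on which $\Tr$ is finite.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar{q}$ be another fundamental domain and let $x \in \M^L$. Then
\[ \Tr(qx^*xq) = \sum_{l} \Vert l(\bar{q})xq \Vert_2^2 = \sum_{l} \Vert \bar{q} \, x \, l^{-1}(q) \Vert_2^2 = \Tr(\bar{q}xx^*\bar{q}). \]
This gives the trace property and the independence of $q$, and hence the invariance. If $xq = 0$, then $x\,l(q) = 0$ for all $l$, so $x = 0$. For $(b)$ note that $\Tr(x) = \sum_l \Tr(l(q)\,x\,l(q)) = \vert L \vert \Tr_L(x)$ for positive $x \in \M^L$.
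\end{proof}

\subsection*{Families}

Suppose that $H$ and $L$ act on $\M$, that the actions commute, and that each has a fundamental domain. Let $X$ be a countable $L$-set. We denote the stabilizer of $x \in X$ by $L_x$.

\begin{definition}
An \emph{$L$-family over $X$} is a family $k = (k_x)_{x \in X}$ of positive elements of $\M$ with $l(k_x) = k_{lx}$ for all $l, x$ and with $\sum_x k_x \leq 1$. It is \emph{$H$-invariant} if $H$ fixes every $k_x$.
\end{definition}

\begin{lemma}\label{Lemma: families}
The following hold:
\begin{enumerate}
\item If $k$ is an $L$-family over $X$ and $x \in X$, then $\Tr_{L_x}(k_x) \leq \Tr_L(\sum_y k_y)$.
\item Let $k^1, \ldots, k^s$ be $H$-invariant $L$-families over $X_1, \ldots, X_s$. Then the elements $z^*z$, where $z = (k^1_{x_1})^{1/2} \cdots (k^s_{x_s})^{1/2}$, form an $H$-invariant $L$-family over $X_1 \times \cdots \times X_s$.
\end{enumerate}
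\end{lemma}
\begin{proof}
Let $q$ be a fundamental domain for $L$ and let $l$ run through representatives of the cosets $L_x l$. Then $\Tr_{L_x}(k_x) = \sum_l \Tr(l(q) k_x l(q)) = \sum_l \Tr(q k_{l^{-1}x} q)$, and the points $l^{-1}x$ are distinct. This shows $(a)$. For $(b)$ we sum first over $x_1$, then over $x_2$, and so on.
\end{proof}

\section{The group $\Gamma$}\label{Section: The group}

\begin{convention}
From now on $R$ is an infinite torsion-free hyperbolic group with property (T). In particular, $R$ is not cyclic. We fix distinct non-trivial generators $r_1, \ldots, r_m$ of $R$ and put $r_0 := 1$, $D := 2m+2$ and $n := 2D+1$. Indices $i, j \in \{1, \ldots, n\}$ are read modulo $n$, and $d$ always lies in $\{1, \ldots, D\}$. Every pair of distinct indices can be written uniquely as $\{i, i+d\}$.
\end{convention}

\subsection*{The construction}

By Lemma \ref{Lemma: hyperbolic}$(b)$ there are pairwise non-commensurable elements $a, b, g_1, g_2 \in R$ which are not proper powers and are not commensurable with any $r_\mu^{-1} r_\nu$, $\mu \neq \nu$. We define
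\[ z_{2\nu+1} := r_\nu a r_\nu^{-1}, \qquad z_{2\nu+2} := r_\nu b r_\nu^{-1} \qquad (0 \leq \nu \leq m). \]
The elements $z_1, \ldots, z_D, g_1, g_2$ generate distinct maximal cyclic subgroups. We fix $N$ such that their $N$-th powers freely generate a quasiconvex subgroup. The group $\langle g_1^N, g_2^N \rangle$ contains a free product of $D$ free groups of rank $2$. Using Lemma \ref{Lemma: hyperbolic}$(b)$ again, we choose $c_d$ in the $d$-th factor in such a way that
\begin{equation}\label{Equation: choice}
a, b, c_1, \ldots, c_D \text{ are pairwise non-commensurable and are not proper powers.}
\end{equation}
For $1 \leq i \leq n$ let $R_i$ be a copy of $R$, let $N_i := iN$, and define
\[ x_{i,i+d} := z_d^{N_i} \in R_i, \qquad x_{i,i-d} := c_d \in R_i. \]
The elements $x_{ij}$ with $j \neq i$ freely generate a subgroup $C_i$ of $R_i$. It is quasiconvex, being a finitely generated subgroup of a quasiconvex free group. We define
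\[ \Gamma := \langle R_1, \ldots, R_n \mid x_{ij} = x_{ji} \text{ for all } i \neq j \rangle. \]

Let $F$ be the free group with one generator $x_{ij} = x_{ji}$ for each pair $\{i, j\}$. Then $C_i$ is a free factor of $F$, and $\Gamma$ is the fundamental group of the star of groups with central vertex group $F$, outer vertex groups $R_i$ and edge groups $C_i$. Thus $F$ and the $R_i$ embed in $\Gamma$, we have $F \cap R_i = C_i$, and $\Gamma$ is torsion-free. Let $T$ be the Bass--Serre tree. Its vertices are the cosets $\gamma F$ and $\gamma R_i$, and two of them are adjacent if they are $\gamma F$ and $\gamma R_i$ for some $\gamma$ and $i$.

\begin{definition}
A \emph{chamber} is an element of $\Gamma$. A \emph{block of type $i$} is a coset $\gamma R_i$. A \emph{panel} is a coset $\gamma \langle x_{i,i+d} \rangle = \gamma R_i \cap \gamma R_{i+d}$. We call $\gamma R_i$ its \emph{head} and $\gamma R_{i+d}$ its \emph{tail}. These are the only two blocks containing the panel.
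\end{definition}

\begin{lemma}\label{Lemma: distance two}
Let $B_1 \neq B_2$ be blocks adjacent in $T$ to the vertex $\gamma F$. Then $B_1 \cap B_2 \subseteq \gamma F$. If some $g \neq 1$ stabilizes both blocks, then $B_1 \cap B_2$ is a $g$-invariant panel.
\end{lemma}
\begin{proof}
If $\delta \in B_1 \cap B_2$, then $\delta F$ is a common neighbor of the two blocks, and hence $\delta F = \gamma F$. For the second assertion we may assume $\gamma = 1$, so that $g \in F$. The sets $B_1 \cap F$ and $B_2 \cap F$ are distinct cosets of some $C_i$ and $C_j$. They span $g$-invariant subtrees of the Cayley tree of $F$, and both subtrees contain the axis of $g$. Thus the cosets meet, $i \neq j$, and their intersection is a coset of $C_i \cap C_j = \langle x_{ij} \rangle$.
\end{proof}

\begin{lemma}\label{Lemma: star}
Let $1 \neq g \in \Gamma$ stabilize at least two blocks. Consider the graph whose vertices are the $g$-invariant blocks and whose edges are the $g$-invariant panels. This graph is a star, and all its edges have the same head.
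\end{lemma}
\begin{proof}
The fixed point set of $g$ in $T$ is a subtree, so the graph is connected by Lemma \ref{Lemma: distance two}. It suffices to show that the tail of every edge has degree $1$. After a translation the tail is $R_j$ and the edge is $\langle c_d \rangle \subseteq R_j$, so that $g \in \langle c_d \rangle$. Any edge at $R_j$ has the form $\delta \langle x_{jl} \rangle$ with $\delta \in R_j$ and $g \in \delta \langle x_{jl} \rangle \delta^{-1}$. By \eqref{Equation: choice} we have $x_{jl} = c_d$, and $\delta \in \langle c_d \rangle$ by Lemma \ref{Lemma: hyperbolic}$(a)$. Hence the two edges coincide.
\end{proof}

\begin{proposition}\label{Proposition: hyperbolic}
The group $\Gamma$ is hyperbolic, and each $R_i$ is quasiconvex in $\Gamma$.
\end{proposition}
\begin{proof}
By Lemma \ref{Lemma: star} the fixed point set in $T$ of a non-trivial element has diameter at most $6$. Thus Theorem \ref{Theorem: combination} applies.
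\end{proof}

\subsection*{Walls}

A \emph{wall} is a subgroup of $\Gamma$ of the form
\[ w_{i,d}(\gamma) := \gamma \langle z_d \rangle \gamma^{-1}, \qquad \text{where } z_d \text{ is taken in } R_i. \]
The group $\Gamma$ acts on the set of walls by conjugation. A block $B$ \emph{lies on} the wall $w$ if $\Gamma_B \cap w \neq 1$. Note that $w_{i,d}(\gamma)$ contains the stabilizer of the panel $\gamma \langle x_{i,i+d} \rangle$. Hence $\gamma R_i$ and $\gamma R_{i+d}$ both lie on $w_{i,d}(\gamma)$. For $r_\nu \in R_i$ we have
\begin{equation}\label{Equation: marking}
w_{i,1}(\gamma r_\nu) = w_{i,2\nu+1}(\gamma), \qquad w_{i,2}(\gamma r_\nu) = w_{i,2\nu+2}(\gamma).
\end{equation}

\begin{lemma}\label{Lemma: walls}
The following hold:
\begin{enumerate}
\item The blocks on $w = w_{i,d}(\gamma)$ are $\gamma R_i$ and exactly $(m+1)N_i$ others. Each of the others meets $\gamma R_i$ and has type different from $i$. In particular, $w$ determines $i$ and $\gamma R_i$. We call them the \emph{type} and the \emph{center} of $w$.
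\item Walls are maximal cyclic subgroups of $\Gamma$. Hence every wall is its own stabilizer, and distinct walls intersect trivially.
\item Two distinct blocks lie on at most one common wall. If there is none, their common stabilizer is trivial. Otherwise it is a non-trivial subgroup of this wall.
\item The types of the walls on which a given block of type $i$ lies are precisely $i-D, \ldots, i-1, i$.
\item For fixed $\gamma$ the walls $w_{i,d}(\gamma)$ are pairwise distinct. For fixed $i$ the walls $w_{i,1}(\gamma)$ and $w_{i,2}(\gamma)$ determine $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $(a)$ and $(b)$ we may assume by \eqref{Equation: marking} that $w = \langle z \rangle \leq R_i$ with $z \in \{a, b\}$. A block lies on $w$ if and only if it is stabilized by $g = z^{sN_i}$ for some $s \geq 1$. By \eqref{Equation: choice} and Lemma \ref{Lemma: hyperbolic}$(a)$, a panel $\delta \langle x_{ij} \rangle \subseteq R_i$ is $g$-invariant if and only if $x_{ij} = r_\nu z^{N_i} r_\nu^{-1}$ and $\delta r_\nu \in \langle z \rangle$ for some $\nu$. There are $(m+1)N_i \geq 2$ such panels. They do not depend on $s$, and they have head $R_i$. Now $(a)$ follows from Lemma \ref{Lemma: star}. An element commuting with $z$ permutes the blocks on $w$ and preserves types. So it stabilizes $R_i$, and therefore lies in $\langle z \rangle$. This shows $(b)$.

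Let $B_1 \neq B_2$ be blocks with non-trivial common stabilizer $S$, and let $B$ be the block following $B_1$ on the geodesic $[B_1, B_2]$ of $T$. By Lemma \ref{Lemma: distance two} the group $S$ stabilizes the panel $B_1 \cap B$. Hence $S$ lies in a wall, and both blocks lie on this wall. Conversely, since walls are cyclic, any wall through $B_1$ and $B_2$ meets their common stabilizer non-trivially. Together with $(b)$ this gives $(c)$.

A block on a wall of type $j$ is the head or the tail of a panel whose head has type $j$. Conversely, $\gamma R_i$ lies on $w_{i,1}(\gamma)$ and on $w_{i-d,d}(\gamma)$. This gives $(d)$. The first part of $(e)$ follows from $(a)$ and the choice of the $z_d$. The second part follows from $(b)$ and $\langle a \rangle \cap \langle b \rangle = 1$.
\end{proof}

\section{Triangles}\label{Section: Triangles}

\begin{definition}
Three distinct blocks form a \emph{triangle} if the following hold:
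\begin{enumerate}[label=(T\arabic*)]
\item Any two of them lie on a common wall.
\item The three walls obtained in this way are pairwise distinct.
\end{enumerate}
\end{definition}

Two blocks on a common wall can be disjoint. The next lemma shows that this does not happen in a triangle.

\begin{lemma}\label{Lemma: triangle}
Any two blocks of a triangle meet.
\end{lemma}
\begin{proof}
Let $\{B_1, B_2, B_3\}$ be a triangle and assume $B_1 \cap B_2 = \emptyset$. Let $w$ be the wall through $B_1$ and $B_2$, and let $B_0$ be its center. By Lemma \ref{Lemma: walls}$(a)$ the blocks $B_1$ and $B_2$ differ from $B_0$ and have distance $2$ from it in $T$. By Lemma \ref{Lemma: distance two} they have no common neighbor. Hence $B_0$ lies on the geodesic $[B_1, B_2]$, and by symmetry we may assume that it lies on $[B_1, B_3]$. Then
\[ 1 \neq \Gamma_{B_1} \cap \Gamma_{B_3} \leq \Gamma_{B_1} \cap \Gamma_{B_0} \leq w \]
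by Lemma \ref{Lemma: walls}$(c)$. Thus $B_3$ lies on $w$, which contradicts (T2).
\end{proof}

\begin{theorem}\label{Theorem: triangle}
Let $B_1, \ldots, B_s$ be blocks, $s \geq 3$, any three of which form a triangle. Then $B_1 \cap \cdots \cap B_s$ consists of exactly one chamber.
\end{theorem}
\begin{proof}
By Lemma \ref{Lemma: triangle} the blocks meet pairwise. Hence they have distinct types and pairwise distance $2$ in $T$. As $T$ is a tree, they have a common neighbor, and we may assume that it is $F$. By Lemma \ref{Lemma: distance two} all pairwise intersections lie in $F$. The sets $B_j \cap F$ are therefore pairwise intersecting subtrees of the Cayley tree of $F$, and they have a common vertex by the Helly property of trees. Their intersection is a coset of the intersection of at least three of the groups $C_i$. This group is trivial, because every generator of $F$ lies in only two of the $C_i$.
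\end{proof}

\section{Kazhdan groups and trees}\label{Section: Kazhdan}

\begin{convention}
In this section $H$ and $L$ are groups with commuting actions on $\M$, each of which has a fundamental domain.
\end{convention}

\begin{proposition}\label{Proposition: tree}
Suppose that $H$ has property (T) and that $L$ acts on a tree with countable vertex set $V$. Let $f \neq 0$ be a projection fixed by $H \times L$ with $\Tr_L(f) < \infty$. Then there exists a non-zero $H$-invariant $L$-family $k$ over $V$ with $\sum_v k_v \leq f$.
\end{proposition}
\begin{proof}
Let $\C$ be the set of $L$-families over $V$ with sum at most $f$. It is convex, it is compact for coordinatewise weak$^*$ convergence, and $H$ acts on it. Fix a fundamental domain $q$ for $L$ and a vertex $o$, and put $\zeta := fq \in L^2(\M)$. Then $\zeta \neq 0$. The elements $k^0_v := \sum_{l:\, lo = v} f\,l(q)f$ form a family $k^0 \in \C$ with sum $f$.

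For $0 < t < 1$ the kernel $t^{d(u,v)}$ on $V$ is positive definite (cf.\ \cite[Appendix C]{BHV08}). Let $\H_t$ be the Hilbert space spanned by unit vectors $\xi_v$ with $\langle \xi_u, \xi_v \rangle = t^{d(u,v)}$. Let $k \in \C$, let $\omega \in L^2(\M)$, and let $(\theta_v)$ be a bounded family in $\H_t$. The map $(\omega_v) \mapsto \sum_v (k_v^{1/2} \otimes 1)\omega_v$ from $\bigoplus_v L^2(\M) \otimes \H_t$ to $L^2(\M) \otimes \H_t$ is a contraction. Applying it to $\omega_v = k_v^{1/2}\omega \otimes \theta_v$, we obtain
\begin{equation}\label{Equation: estimate}
\Big\Vert \sum_v k_v\omega \otimes \theta_v \Big\Vert^2 \leq \sum_v \langle k_v\omega, \omega \rangle \Vert \theta_v \Vert^2.
\end{equation}
In particular, $U_k \omega := \sum_v k_v\omega \otimes \xi_v$ defines a contraction. We put $\hat{k} := U_k\zeta$. For $k, k' \in \C$ the operator $U_{k'}^* U_k = \sum_{u,v} t^{d(u,v)} k'_u k_v$ lies in $f\M^L f$, and $\langle \hat{k}, \hat{k}' \rangle = \Tr_L(U_{k'}^* U_k)$. As $\Tr_L$ is $H$-invariant, the rule $\hat{k} \mapsto \widehat{hk}$ defines a unitary representation of $H$ on the closed span $\K_t$ of the vectors $\hat{k}$.

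\emph{Claim 1: For some $t$ there is an $H$-fixed vector $\eta \in \K_t$ with $\langle \hat{k}^0, \eta \rangle > 0$.}

If $k \in \C$ has sum $f$, then \eqref{Equation: estimate} gives
\[ \Vert \hat{k} - \zeta \otimes \xi_o \Vert^2 \leq \sum_v \langle k_v\zeta, \zeta \rangle \, (2 - 2t^{d(o,v)}), \]
and this tends to $0$ as $t \to 1$. We apply this to $k^0$ and to $hk^0$ for $h \in H$. It follows that $\Vert \hat{k}^0 \Vert \to \Vert \zeta \Vert$ and $\Vert h\hat{k}^0 - \hat{k}^0 \Vert \to 0$. By property (T), for $t$ close to $1$ the projection $\eta$ of $\hat{k}^0$ onto the fixed vectors is non-zero. We fix such $t$ and $\eta$.

\emph{Claim 2: If a net $(k^\alpha)$ in $\C$ converges to $0$, then a subnet of $(\hat{k}^\alpha)$ converges weakly to $t\hat{k}'$ for some $k' \in \C$.}

Let $K$ be the weak closure of $\{ \xi_v \mid v \in V \}$. Every sequence $(v_s)$ of vertices has a subsequence of one of two kinds. Either $d(o, v_s) \to \infty$, or there are a vertex $v$ and an integer $j \geq 0$ such that for each $u \in V$ we eventually have $d(v_s, u) = d(v, u) + j$. (If $d(o, v_s)$ is constant, take for $v$ the end of a longest initial segment shared by infinitely many of the geodesics $[o, v_s]$.) Hence $K$ is a countable compact space contained in $\{0\} \cup \{ t^j\xi_v \mid j \geq 0, v \in V \}$. Each $\xi_v$ is isolated in $K$, since $\langle \kappa, \xi_v \rangle \leq t$ for all other $\kappa \in K$.

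Consider the positive $L$-equivariant maps $C(K) \to \M$, $\varphi \mapsto \sum_v \varphi(\xi_v) k^\alpha_v$. Along a subnet they converge pointwise weak$^*$ to a positive $L$-equivariant map $\Theta$ with $\Theta(1) \leq f$. As $K$ is countable, there is an $L$-family $(\Theta_\kappa)$ over $K$ with $\Theta(\varphi) = \sum_\kappa \varphi(\kappa)\Theta_\kappa$. We put $\Theta_\kappa := 0$ for $\kappa \notin K$. As $\xi_v$ is isolated, we have $\Theta_{\xi_v} = \lim_\alpha k^\alpha_v = 0$. Now $k'_v := \sum_{j \geq 1} t^{j-1}\Theta_{t^j\xi_v}$ defines an element of $\C$. Taking $\varphi = \langle \cdot, \xi_u \rangle$, we see that
\[ \sum_v \langle \xi_v, \xi_u \rangle k^\alpha_v \longrightarrow t \sum_v \langle \xi_v, \xi_u \rangle k'_v \]
for every $u \in V$. The vectors $\hat{k}^\alpha$ are bounded and the $\xi_u$ span $\H_t$, so the claim follows.

Let $\mu := \sup_{k \in \C} \mathrm{Re} \langle \hat{k}, \eta \rangle$. Then $0 < \mu < \infty$, and we choose $k \in \C$ with $\mathrm{Re} \langle \hat{k}, \eta \rangle > t\mu$. We use a second Hilbert norm, namely $\Vert k \Vert^2 := \sum_v \Vert k_v q \Vert_2^2$. On $\C$ it is finite, as $\Vert k \Vert^2 \leq \Tr_L(f)$. It is a norm on the span of $\C$ and is $H$-invariant, by Lemma \ref{Lemma: trace}$(a)$ applied to the diagonal action of $L$ on $\M \ot \ell^\infty(V)$. The closed convex hull of the orbit $Hk$ for this norm has a unique point of minimal norm. This point is $H$-fixed and is the limit of convex combinations $k^\alpha$ of elements of $Hk$. After passing to a subnet, the $k^\alpha$ also converge coordinatewise to some $k^* \in \C$, and the two limits agree. Thus $k^*$ is $H$-invariant.

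Since $\eta$ is fixed, $\langle \hat{k}^\alpha, \eta \rangle = \langle \hat{k}, \eta \rangle$ for all $\alpha$. If $k^*$ were zero, Claim 2 would give $\mathrm{Re} \langle \hat{k}, \eta \rangle \leq t\mu$. Hence $k^* \neq 0$.
\end{proof}

\begin{corollary}\label{Corollary: vanishing}
Suppose that $H$ is infinite and that $\Tr_L(1) < \infty$. Let $k^1, \ldots, k^s$ be $H$-invariant $L$-families over $X_1, \ldots, X_s$, and let $S \leq L$ be the common stabilizer of points $x_i \in X_i$. Assume that $S$ is trivial, or that $S$ is free and $H$ has property (T). Then $(k^1_{x_1})^{1/2} \cdots (k^s_{x_s})^{1/2} = 0$.
\end{corollary}
\begin{proof}
Let $z$ be this product. By Lemma \ref{Lemma: families} the element $z^*z$ is fixed by $H \times S$ and $\Tr_S(z^*z) < \infty$. If $S = 1$, then $z = 0$ by Lemma \ref{Lemma: trace}$(b)$. In the second case assume $z \neq 0$. Then $z^*z$ has a non-zero spectral projection $f$ with $\Tr_S(f) < \infty$. We apply Proposition \ref{Proposition: tree} to the free action of $S$ on its Cayley tree. By Lemma \ref{Lemma: families}$(a)$ we obtain a non-zero positive $H$-fixed element of finite trace. This contradicts Lemma \ref{Lemma: trace}$(b)$.
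\end{proof}

\section{Self-couplings}\label{Section: Self-couplings}

\begin{convention}
In this section $\M$ is a von Neumann coupling between $\Gamma$ and a second copy $\Gamma'$ of $\Gamma$. Primes denote chambers, blocks and walls of the second copy, and a \emph{family} is a $\Gamma'$-family. Every statement also holds with the two copies interchanged.
\end{convention}

\subsection*{Blocks and walls}

Let $X$ be the set of blocks or the set of walls. A \emph{correspondence on $X$} consists of projections $e(x, x') \in \M$, for $x \in X$ and $x' \in X'$, such that
\[ (\gamma, \gamma')\, e(x, x') = e(\gamma x, \gamma' x') \qquad \text{and} \qquad \sum_{x'} e(x, x') = 1. \]
For fixed $x$ these projections form a $\Gamma_x$-invariant family over $X'$.

\begin{lemma}\label{Lemma: columns}
Suppose that a correspondence $e$ on $X$ exists, and that one exists also when the two copies are interchanged. Then $\sum_x e(x, x') = 1$ for all $x'$.
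\end{lemma}
\begin{proof}
Write the second correspondence as $\bar{e}(x, x')$, so that $\sum_x \bar{e}(x, x') = 1$. Fix $x$ and put $h_y := \sum_{x'} e(x, x')\bar{e}(y, x')e(x, x')$ for $y \in X$. These elements are positive and $\Gamma'$-fixed, and their sum is $1$. Moreover, $g(h_y) = h_{gy}$ for $g \in \Gamma_x$. Thus the function $y \mapsto \Tr_{\Gamma'}(h_y)$ is summable and $\Gamma_x$-invariant. By Lemma \ref{Lemma: walls}$(b)$ and $(c)$ the $\Gamma_x$-orbit of every $y \neq x$ is infinite, so $h_y = 0$. This means $e(x, x') \leq \bar{e}(x, x')$. By symmetry $e = \bar{e}$.
\end{proof}

\begin{lemma}\label{Lemma: blocks correspond}
There exists a correspondence on the set of blocks.
\end{lemma}
\begin{proof}
Let $B$ be a block. The group $\Gamma_B$ is infinite and has property (T). Let $k$ and $\bar{k}$ be $\Gamma_B$-invariant families over the vertex set of $T'$. The stabilizer of a vertex which is not a block is free, and so is the common stabilizer of two distinct vertices. By Corollary \ref{Corollary: vanishing} the family $k$ vanishes outside the blocks, and $k_u\bar{k}_v = 0$ for $u \neq v$.

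Let $e(B, B')$ be the join of the support projections of $k_{B'}$ over all such families $k$. For fixed $B$ these projections are pairwise orthogonal, and the definition is equivariant under $\Gamma \times \Gamma'$. The projection $f := 1 - \sum_{B'} e(B, B')$ is fixed by $\Gamma_B \times \Gamma'$ and is orthogonal to every family $k$ as above. By Proposition \ref{Proposition: tree} it is zero.
\end{proof}

\begin{lemma}\label{Lemma: walls correspond}
There exists a correspondence on the set of walls.
\end{lemma}
\begin{proof}
Let $w$ be a wall and let $B_1 \neq B_2$ be blocks on $w$. Their common stabilizer $H$ is an infinite subgroup of $w$. The elements
\[ e(B_1, B_1')\, e(B_2, B_2')\, e(B_1, B_1') \]
form an $H$-invariant family over the pairs $(B_1', B_2')$, with sum $1$. They vanish if $B_1' = B_2'$, by Lemma \ref{Lemma: columns}. They also vanish if $B_1'$ and $B_2'$ lie on no common wall, by Lemma \ref{Lemma: walls}$(c)$ and Corollary \ref{Corollary: vanishing}. Summing over the pairs of distinct blocks on each wall, we obtain an $H$-invariant family $k$ over the walls with sum $1$.

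Let $\bar{k}$ be any $H$-invariant family over the walls with sum $1$. Distinct walls $u' \neq w'$ have trivial common stabilizer, so $k_{u'}\bar{k}_{w'} = 0$ by Corollary \ref{Corollary: vanishing}. Hence $k_{w'} = k_{w'}\bar{k}_{w'} = \bar{k}_{w'}$. Thus $k$ is unique and consists of projections. As $w$ centralizes $H$, uniqueness implies that $k$ is $w$-invariant. So $k$ is the only $w$-invariant family over the walls with sum $1$, and $e(w, w') := k_{w'}$ is a correspondence.
\end{proof}

We denote both correspondences by $e$. By Lemma \ref{Lemma: columns} their rows and their columns sum to $1$.

\begin{lemma}\label{Lemma: incidence}
Let $B, B'$ be blocks and let $w, w'$ be walls. Then the following hold:
\begin{enumerate}
\item If $e(B, B')e(w, w') \neq 0$, then $B$ lies on $w$ if and only if $B'$ lies on $w'$.
\item If $B$ lies on $w$, then $e(B, B')$ commutes with $e(w, w')$.
\item If $e(w, w') \neq 0$, then $w$ and $w'$ have the same type.
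\item If $e(B, B') \neq 0$, then $B$ and $B'$ have the same type.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $B$ lies on $w$. Then the families $e(B, \cdot)$ and $e(w, \cdot)$ are invariant under the infinite group $\Gamma_B \cap w$. By Corollary \ref{Corollary: vanishing} we have $e(B, B')e(w, w') = 0$ if $B'$ does not lie on $w'$, and $e(w, u')e(B, B')e(w, w') = 0$ if $u' \neq w'$. The first equation and its symmetric version give $(a)$. The second gives $(b)$.

Let $s$ and $s'$ be the numbers of blocks on $w$ and $w'$. We multiply $e(w, w')$ by the sum of the $e(B, B')$ with $B$ on $w$ and $B'$ on $w'$. By $(a)$, summing first over $B'$ gives $s\,e(w, w')$, and summing first over $B$ gives $s'e(w, w')$. Thus $e(w, w') \neq 0$ implies $s = s'$, and $(c)$ follows from Lemma \ref{Lemma: walls}$(a)$.

Suppose $e(B, B') \neq 0$. For every wall $w$ through $B$ there is a wall $w'$ with $e(B, B')e(w, w') \neq 0$. By $(a)$ and $(c)$ it passes through $B'$ and has the type of $w$. Now $(d)$ follows from Lemma \ref{Lemma: walls}$(d)$, as a proper cyclic interval of given length determines its endpoint.
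\end{proof}

\subsection*{Chambers}

\begin{lemma}\label{Lemma: chambers}
For all chambers $\gamma, \gamma'$ the element $e(\gamma, \gamma') := \prod_{i=1}^n e(\gamma R_i, \gamma' R_i)$ is a projection. We have $\sum_{\gamma'} e(\gamma, \gamma') = 1$, and
\[ e(\gamma, \gamma') \leq e(w_{i,d}(\gamma), w_{i,d}(\gamma')) \qquad \text{for all } i, d. \]
\end{lemma}
\begin{proof}
We fix $\gamma$ and abbreviate $B_i := \gamma R_i$ and $w_{i,d} := w_{i,d}(\gamma)$.

\emph{Claim: The families $e(B_1, \cdot), \ldots, e(B_n, \cdot)$ commute with each other.}

By Lemma \ref{Lemma: incidence}, the product $e(B_i, B')e(w_{i,d}, w')$ can only be non-zero if $B'$ and $w'$ have type $i$ and $B'$ lies on $w'$, that is, if $B'$ is the center of $w'$. Hence $e(B_i, B')$ is the sum of the projections $e(w_{i,d}, w')$ over the walls $w'$ with center $B'$. As $B_{i+d}$ lies on $w_{i,d}$, each of these commutes with $e(B_{i+d}, \cdot)$ by Lemma \ref{Lemma: incidence}$(b)$. Every pair of indices has the form $\{i, i+d\}$, so the claim follows.

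Thus the products $f = \prod_i e(B_i, B_i')$, for all choices of blocks $B_1', \ldots, B_n'$, are projections with sum $1$. Suppose $f \neq 0$. Then $B_i'$ has type $i$. If $f\,e(w_{i,d}, w') \neq 0$, then $B_i'$ and $B_{i+d}'$ both lie on $w'$ by Lemma \ref{Lemma: incidence}$(a)$. By Lemma \ref{Lemma: walls}$(c)$ there is therefore exactly one such wall $w'_{i,d}$, and $f \leq e(w_{i,d}, w'_{i,d})$. The walls $w_{i,d}$ are pairwise distinct and the columns of $e$ sum to $1$. Hence the walls $w'_{i,d}$ are pairwise distinct as well.

This shows that any three of the blocks $B_i'$ form a triangle. By Theorem \ref{Theorem: triangle} there is a unique chamber $\gamma'$ with $B_i' = \gamma' R_i$ for all $i$. Then $f = e(\gamma, \gamma')$ and $w'_{i,d} = w_{i,d}(\gamma')$. Distinct chambers give distinct tuples of blocks, so the lemma follows.
\end{proof}

\begin{theorem}\label{Theorem: self-coupling}
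There exists a projection $E \in \M$ which is fixed by $(\gamma, \gamma)$ for all $\gamma \in \Gamma$ and which is a fundamental domain for both copies of $\Gamma$.
\end{theorem}
\begin{proof}
Let $r = r_\nu \in R_i$ and suppose $e(\gamma, \gamma')e(\gamma r, \delta') \neq 0$. Let $d \in \{1, 2\}$. By Lemma \ref{Lemma: chambers} and \eqref{Equation: marking} we have
\[ e(\gamma, \gamma') \leq e(w_{i,d}(\gamma r), w_{i,d}(\gamma' r)), \qquad e(\gamma r, \delta') \leq e(w_{i,d}(\gamma r), w_{i,d}(\delta')). \]
Hence $w_{i,d}(\delta') = w_{i,d}(\gamma' r)$ for $d = 1, 2$, and Lemma \ref{Lemma: walls}$(e)$ gives $\delta' = \gamma' r$. Both $e(\gamma, \cdot)$ and $e(\gamma r, \cdot)$ have sum $1$, so $e(\gamma, \gamma') = e(\gamma r, \gamma' r)$.

The elements $r_\nu \in R_i$ generate $\Gamma$. Thus $E := e(1, 1)$ satisfies $(\gamma, \gamma)E = e(\gamma, \gamma) = E$. It is a fundamental domain for $\Gamma'$ by Lemma \ref{Lemma: chambers}, and for $\Gamma$ because $(\gamma, 1)E = (1, \gamma^{-1})E$.
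\end{proof}

\section{The main result}\label{Section: Main result}

We now pass from self-couplings to arbitrary couplings. For measure equivalence this step goes back to \cite{Fu99a}. In general it needs a commutation argument in a triple tensor product, which is related to the use of coassociativity in \cite{IPV13}.

\begin{convention}
In this section $\M$ is a von Neumann coupling between $\Gamma$ and a countable group $\Lambda$, and $p$ and $q$ are fundamental domains for $\Gamma$ and $\Lambda$. Replacing $\M$ by the algebra generated by the translates of $p$ and $q$, we assume that it has separable predual. We let $\Lambda$ act diagonally on tensor powers of $\M$.
\end{convention}

The algebra $\N := (\M \ot \M)^\Lambda$ with the trace $\Tr_\Lambda$ carries commuting actions of two copies of $\Gamma$. The projection $\sum_\lambda \lambda(p) \otimes \lambda(q) \in \N$ is a fundamental domain for the first copy. Its trace, computed with the fundamental domain $1 \otimes q$ for $\Lambda$, is $\Tr(p)\Tr(q) < \infty$. The second copy is treated in the same way. So $\Tr_\Lambda$ is semifinite and $\N$ is a von Neumann coupling (cf.\ \cite{IPR24}).

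Let $E \in \N$ be as in Theorem \ref{Theorem: self-coupling} and put $E_g := (g, 1)E$ for $g \in \Gamma$. Then $\sum_g E_g = 1$ and $(\gamma_1, \gamma_2)E_g = E_{\gamma_1 g \gamma_2^{-1}}$. For $1 \leq i < j \leq 3$ we write $E^{ij}_g$ for the element $E_g$ placed in the legs $i, j$ of $\N_3 := (\M \ot \M \ot \M)^\Lambda$, and we put $E^{ij} := E^{ij}_1$.

\begin{lemma}\label{Lemma: commutation}
All the projections $E^{ij}_g$ commute, and $E^{12}_g E^{23}_h \leq E^{13}_{gh}$ for all $g, h \in \Gamma$.
\end{lemma}
\begin{proof}
The group $\Gamma^3$ acts on $(\N_3, \Tr_\Lambda)$, and its diagonal fixes each $E^{ij}$. Let $(x, y, z)$ be any ordering of $E^{12}, E^{23}, E^{13}$. Let $l$ be the leg not used by $x$, and let $i$ be a leg used by $x$. The $l$-th copy of $\Gamma$ fixes $x$. It has $y$ as a fundamental domain, and also $\tilde{p} := \sum_\lambda \lambda(q)_i \lambda(p)_l$, where the subscripts denote legs. By Lemma \ref{Lemma: trace}$(a)$,
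\[ \Vert xy \Vert_2^2 = \Tr_\Lambda(yxy) = \Tr_\Lambda(\tilde{p}x\tilde{p}) = \Tr_\Lambda(E)\Tr(p) < \infty. \]
In the last equality we computed $\Tr_\Lambda$ with the fundamental domain $q_i$.

Write $z_g$ for the projection $E_g$ placed in the legs of $z$. The function $g \mapsto \Vert z_g xy \Vert_2^2$ is summable. It is invariant under conjugation, as one sees by applying the diagonal of $\Gamma^3$. All non-trivial conjugacy classes of $\Gamma$ are infinite, so the function vanishes for $g \neq 1$. Hence $zxy = xy$ for every ordering.

Taking adjoints in $zyx = yx$ gives $xyz = xy$, and we also have $xyz = yz$. Thus $xy = yz$, and therefore $yxy = xy$. So $xy$ is self-adjoint, which means that $x$ and $y$ commute. Moreover, $xy \leq z$. The lemma follows by applying elements of $\Gamma^3$.
\end{proof}

\begin{theorem}\label{Theorem: main}
There exist a homomorphism $\rho: \Lambda \to \Gamma$ with finite kernel and image of finite index, and a fundamental domain $e \in \M$ for $\Gamma$ which is fixed by all $(\rho(\lambda), \lambda)$.
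\end{theorem}
\begin{proof}
Let $\A \subseteq \M$ be the von Neumann algebra generated by the slices $(\id \otimes \omega)(E_g)$ and $(\omega \otimes \id)(E_g)$, where $\omega \in \M_*$ and $g \in \Gamma$. It is invariant under $\Gamma \times \Lambda$. Slicing the commutation relations of Lemma \ref{Lemma: commutation} in two legs shows that $\A$ is abelian. By the commutation theorem for tensor products, $E_g \in \A \ot \A$.

We write $\A = L^\infty(\Omega)$, where $\Omega$ is a standard probability space with a non-singular action of $\Gamma \times \Lambda$. Define $\Phi: \Omega \times \Omega \to \Gamma$ by letting $\Phi^{-1}(g)$ be the support of $E_g$. Almost everywhere we have
\[ \Phi(\gamma x, y) = \gamma\Phi(x, y), \qquad \Phi(\lambda x, \lambda y) = \Phi(x, y), \qquad \Phi(x, y)\Phi(y, z) = \Phi(x, z). \]
By Fubini's theorem we can choose $z$ such that $\Psi := \Phi(\cdot, z)$ satisfies $\Psi(\gamma x) = \gamma\Psi(x)$ and $\Phi(x, y) = \Psi(x)\Psi(y)^{-1}$ almost everywhere. The second identity above then shows that $\Psi(\lambda x)^{-1}\Psi(x)$ is essentially constant. Calling its value $\rho(\lambda)$, we have $\Psi(\lambda x) = \Psi(x)\rho(\lambda)^{-1}$, and $\rho$ is a homomorphism. The characteristic function $e$ of $\Psi^{-1}(1)$ is a fundamental domain for $\Gamma$ and is fixed by all $(\rho(\lambda), \lambda)$.

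We have $0 < \Tr(e) = \Tr(p) < \infty$. For every $\gamma \in \Gamma$,
\[ \sum_{\lambda} \Tr\big(q \cdot \gamma\rho(\lambda)(e)\big) = \sum_{\lambda} \Tr\big(\lambda(q) \cdot \gamma(e)\big) = \Tr(e). \]
Each term on the left occurs $\vert \ker\rho \vert$ times, so $\ker\rho$ is finite. Summing over representatives $\gamma$ of $\Gamma/\rho(\Lambda)$ gives $\vert \ker\rho \vert \Tr(q) = [\Gamma : \rho(\Lambda)]\Tr(e)$. Hence the index is finite.
\end{proof}

Together with Proposition \ref{Proposition: hyperbolic} this proves Theorem \ref{Main theorem}.

\begin{proof}[Proof of Corollary \ref{Main corollary}]
By Lemma \ref{Lemma: hyperbolic}$(d)$ we can choose $R$ so that it contains the given group as a quasiconvex subgroup. Part $(a)$ is the case of an abelian coupling.

For $(b)$ we identify $L\Lambda$ with the factor $M := L\Gamma$ by means of $\theta$, and we let $\tau$ be its trace. Left multiplication by $u_\gamma$ and right multiplication by $v_\lambda^*$ give commuting actions on $B(L^2(M))$ by conjugation. The projection onto $\mathbb{C}1$ is a fundamental domain for both. Hence the projection $e$ of Theorem \ref{Theorem: main} has rank $1$. Let $\xi$ be a unit vector in its range. The vectors $u_\gamma\xi$ are orthonormal, so $\tau(u_\gamma\xi\xi^*) = \tau(u_\gamma)$ for all $\gamma$. Thus $\xi\xi^* = 1$, and $\xi$ is a unitary of $M$. The invariance of $e$ says that $u_{\rho(\lambda)}\xi v_\lambda^*$ is a multiple of $\xi$. So $\xi v_\lambda \xi^* = \chi(\lambda)u_{\rho(\lambda)}$ for scalars $\chi(\lambda)$, which form a character. As the $v_\lambda$ are an orthonormal basis of $L^2(M)$, the map $\rho$ is bijective.

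For $(c)$ let $t$ be in the fundamental group of $M$. Then there is an $M$-bimodule $\H$ of left dimension $t$ and right dimension $1/t$. Let $Q$ be any II$_1$ factor, and let two copies of $\Gamma$ act on $B(\H) \ot Q$ through the left and the right action on $\H$. Modules over the II$_1$ factor $M \ot Q^{\mathrm{op}}$ are classified by their dimension. For the left action we therefore have $\H \otimes L^2(Q) \cong \ell^2\Gamma \otimes \K$, where $\K$ is a right $Q$-module of dimension $t$. The projection onto $\delta_1 \otimes \K$ is a fundamental domain of trace $t$ for the first copy. Likewise, the second copy has a fundamental domain of trace $1/t$. By Theorem \ref{Theorem: self-coupling} and Lemma \ref{Lemma: trace}$(a)$ these traces are equal, so $t = 1$.

For $(d)$ we use the theorem of Popa and Vaes \cite{PV14}: as $\Gamma$ is non-elementary hyperbolic, $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X) \rtimes \Gamma$ up to unitary conjugacy. Hence the two actions are orbit equivalent. This gives a measure coupling $\Sigma$ with $\Sigma/\Lambda \cong X$ and $\Sigma/\Gamma \cong Y$ (cf.\ \cite{Fu99b}). Theorem \ref{Theorem: main} identifies $\Sigma$ with $\Gamma \times Y$, where $\lambda(\gamma, y) = (\gamma\rho(\lambda)^{-1}, \lambda y)$. Thus $\Gamma \curvearrowright X$ is induced from the action of the finite index subgroup $\rho(\Lambda)$ on $Y/\ker\rho$. This is what virtual conjugacy means.
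\end{proof}

\end{document}
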